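\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ls}{\mathscr{L}_s}
\newcommand{\Pos}{\mathscr{P}}
\newcommand{\Dis}{\mathscr{D}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A fractional thin film equation with positive toughness]{\bf On a fractional thin film equation with positive toughness: global existence of planar hydraulic fractures}
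\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard model for a plane crack driven through three-dimensional rock by a viscous fluid is a free boundary problem for the fractional thin film equation $\partial_t u=\div(u^3\nabla(-\Delta)^{1/2}u)$ in $\R^2$. The crack front moves according to the criterion of Griffith and Irwin. We prove that this problem has a global weak solution for every positive toughness and every initial crack of finite energy, with no assumption of symmetry, smallness or regularity. The result holds for $(-\Delta)^s$ and mobility $u^n$ whenever $0<n<\min\{2+1/s,\,2/(1-s)\}$. We also construct global solutions of the model with a fluid lag.

The main step is to show that an upper bound on the stress intensity factor survives weak limits, although the viscous dissipation is supercritical at the front. We use barriers built from conformal maps, and we choose the map according to the distribution of the dissipation.
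\end{abstract}

\maketitle

\section{\bf Introduction}

The subject of this paper is the free boundary problem
\begin{equation}\label{eq:prob}
\begin{cases}
\partial_t u-\div(u^n\nabla p)=Q,\qquad p=\Ls u &\hbox{in }\Omega(t),\\
u=0&\hbox{in }\R^2\setminus\Omega(t),\\
u^n\nabla p\cdot\mathbf{n}=0&\hbox{on }\partial\Omega(t),\\
K\le K_c,\qquad V\ge0,\qquad (K_c-K)V=0&\hbox{on }\partial\Omega(t),
\end{cases}
\end{equation}
where $\Ls=(-\Delta)^s$, $s\in(0,1)$ and $n>0$. The unknowns are the function $u\ge0$ and the open set $\Omega(t)\subset\R^2$, both prescribed at $t=0$. We write $\mathbf n$ for the outer normal and $V$ for the normal velocity of $\partial\Omega(t)$. The \emph{stress intensity factor} $K$ is the boundary value of $u/\operatorname{dist}(\cdot,\partial\Omega(t))^s$. The source $Q\ge0$ and the \emph{toughness} $K_c>0$ are given.

For $s=1/2$ and $n=3$, System \eqref{eq:prob} is the planar three-dimensional model of hydraulic fracturing in impermeable rock; see the review \cite{Det} and, for its numerical treatment, \cite{PD}. The set $\Omega(t)$ is the crack, $u$ is its opening and $p$ is the net pressure of the fluid. The first line combines Poiseuille's law with linear elasticity. The last line says that the rock does not heal, and that it breaks only where $K$ reaches the critical value.

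The mathematical theory has concentrated on the case of zero toughness. Imbert and Mellet \cite{IM11} constructed weak solutions on an interval for $s=1/2$, and Tarhini \cite{Tar} treated all $s$. Segatti and V\'azquez \cite{SV} developed the theory in $\R^d$ for linear mobility and asked for an extension to power mobilities in dimension $d\ge2$. For $n=1$, the gradient flow structure was established in \cite{Lis} and the uniqueness of the self-similar profile in \cite{DV}. Existence and finite speed of propagation for certain power mobilities, with the spectral fractional Laplacian of a bounded domain, are proved in \cite{DLST,ST}. The existence proofs in these works rest on entropy estimates, which give square integrability of $1+s$ derivatives. This regularity excludes the behaviour $u\sim K\operatorname{dist}^s$ with $K>0$. For this reason the function $(1-|x|^2)_+^s$, which describes a penny-shaped crack, has to be discarded in \cite[Section 4]{SV}.

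Positive toughness is singled out in \cite[Section 2.3]{IM11} as a much harder problem. In dimension one, self-similar solutions with $K_c>0$ were found in \cite{IM15} for $s=1/2$ and $1\le n<4$. The local analogue ($s=1$) is the thin film equation with nonzero contact angle, for which one-dimensional weak solutions go back to Otto \cite{Otto}; see also \cite{BGK,Mel}. For plane cracks in a three-dimensional body, the closest result is that of Almi, Dal Maso and Toader \cite{ADT}, where the viscous flow is neglected and the pressure is uniform. Phase-field regularizations are studied in \cite{MWW}. We know of no previous global existence theorem for general data for \eqref{eq:prob}, for any $s$ and $n$.

Our main result, Theorem \ref{th:main}, is that \eqref{eq:prob} has a global weak solution for all data of finite energy, provided that
\begin{equation}\label{eq:range}
0<n<\min\Big\{2+\frac1s,\ \frac{2}{1-s}\Big\}.
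\end{equation}
The initial crack is any open set of finite area, and changes of topology are allowed. For $s=1/2$ the range is $0<n<4$. It contains the physical value $n=3$ and extends up to the exponent identified as critical in \cite{IM15}. The linear mobility of \cite{SV} is covered for every $s$.

At almost every time, our solutions have an open positivity set, on which the pressure is locally in $H^1$ and the flux equals $-u^n\nabla p$. The inequality $K\le K_c$ holds at every point of the front outside a set of Hausdorff dimension less than one. The condition $(K_c-K)V=0$ is imposed in integrated form, through Griffith's energy inequality. We do not prove uniqueness or regularity of the front.

The proof has two parts. In the first we solve the problem with a \emph{fluid lag} (Theorem \ref{th:lag}). In that model the pressure cannot fall below $-\sigma$, where $\sigma$ is the confining stress, and the fluid need not fill the crack \cite{GD,MS}. Our scheme alternates a step for the flow with a step for the crack, the latter in the spirit of Francfort and Marigo \cite{FM}. The lower bound on $p$ lets us adapt an argument of Alt and Caffarelli \cite{AC}; see \cite{CRS} for the fractional one-phase problem.

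The second part is the limit $\sigma\to\infty$, and its difficulty can be seen from scaling. In dimension $d$, the dissipation $\int u^n|\nabla p|^2$ needed to change $K$ by a fixed factor in a ball of radius $r$ is of order $K^{n+2}r^{d-2+s(n-2)}$. In the physical case this is $K^5r^{-1/2}$ for $d=1$, but $K^5r^{1/2}$ for $d=2$. In the plane, therefore, the pressure can pin the front at many small spots at almost no cost. One has to rule out that these spots raise the effective toughness, or leave behind a fine pattern of unbroken rock which changes the law $p=\Ls u$ in the limit. Theorem \ref{th:compact} shows that neither happens.

To prove it we slide a subsolution under $u$. A subsolution with a flat front could be stopped by a single pinning spot. We use one whose front has a notch on every line that carries much dissipation, since the stress is concentrated at the tip of a notch. The notches are needed at all scales and are not small perturbations. They can be handled thanks to an exact inequality (Lemma \ref{lem:conformal}): \emph{if $F$ is a conformal map of the right half-plane and $\phi=\Re F^{-1}$, extended by zero, grows at most linearly, then $\Ls\phi^s\le0$ in $\{\phi>0\}$.} Its proof is a variant of the area method of Prawitz \cite{Pra}. A fixed point argument then puts the notches in the right places.

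\medskip

\noindent{\sc Outline of results.}
Section \ref{sec:prelim} contains notation and three auxiliary lemmas. In Section \ref{sec:existence} we define weak solutions, state the existence theorem and test the definition on penny-shaped cracks. The problem with lag is solved in Section \ref{sec:lag}. The barriers are constructed in Section \ref{sec:barriers} and used in Section \ref{sec:compact} to prove the compactness theorem. Section \ref{sec:limit} completes the proof, and Section \ref{sec:open} lists some open problems.

\section{\bf Preliminary Material}\label{sec:prelim}

We write $B_r(x)$ for an open disc, $B_r=B_r(0)$, and $f_\pm=\max\{\pm f,0\}$. Space integrals without a domain are taken over $\R^2$. We set
\begin{gather*}
\Ls u(x)=c_s\,\mathrm{p.v.}\!\int\frac{u(x)-u(y)}{|x-y|^{2+2s}}\dd y,\\
\langle u,w\rangle=\frac{c_s}2\iint\frac{(u(x)-u(y))(w(x)-w(y))}{|x-y|^{2+2s}}\dd x\dd y,
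\end{gather*}
with $c_s$ chosen so that $[u]^2:=\langle u,u\rangle=\int|\xi|^{2s}|\hat u|^2\dd\xi$. Let $L^1_s$ be the $L^1$ space with weight $(1+|x|)^{-2-2s}$. For $u\in L^1_s$, $\Ls u$ is a distribution. If also $u\in H^s_{loc}$, its action on a compactly supported $w\in H^s$ is $\langle u,w\rangle$. Note that
\begin{equation}\label{eq:disjoint}
\langle v,w\rangle=-c_s\iint\frac{w(x)v(y)}{|x-y|^{2+2s}}\dd x\dd y\qquad\hbox{if }vw=0 .
\end{equation}
By Getoor's formula \cite{Get},
\begin{equation}\label{eq:getoor}
\Ls(1-|x|^2)_+^s=\gamma_s:=4^s\Gamma(1+s)^2\qquad\hbox{in }B_1 .
\end{equation}

For a set $\Omega$ of finite measure we put
\[
\X(\Omega):=\{u\in H^s(\R^2):\ u\ge0,\ u=0\hbox{ a.e. outside }\Omega\}.
\]
By the Sobolev and H\"older inequalities, for $u\in\X(\Omega)$ and $0<a\le 2/(1-s)$ the integral $\int u^a$ is bounded in terms of $[u]$ and $|\Omega|$. Weak convergence in $H^s$ implies strong convergence in $L^1_s$, and in $L^a_{loc}$ for $a<2/(1-s)$.

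We need a mean value formula. The Green function $N$ and the Poisson kernel $P$ of a disc $B_\varrho$, with pole at the origin, satisfy $\Ls N=\delta_0-P$ (see \cite{Land}). Average them over $\varrho\in(1/2,1)$ with a smooth weight. This gives nonnegative kernels $\mathsf N$ and $\mathsf P$ such that $\mathsf N\le C|x|^{2s-2}\chi_{B_1}$, $\mathsf P$ is continuous, $\int\mathsf P=1$ and $\mathsf P\le C(1+|x|)^{-2-2s}$. With $\mathsf P_r=r^{-2}\mathsf P(\cdot/r)$ and $\mathsf N_r=r^{2s-2}\mathsf N(\cdot/r)$, every $u\in L^1_s$ satisfies
\begin{equation}\label{eq:mean}
u=\mathsf P_r*u+\mathsf N_r*\Ls u
\end{equation}
in the sense of distributions. Throughout the paper $q:=2/s$. We have
\begin{equation}\label{eq:green}
\int\mathsf N_r=cr^{2s},\qquad |\mathsf N_r*f(x)|\le Cr^{2s}\Big(\fint_{B_r(x)}|f|^q\Big)^{1/q}.
\end{equation}

\begin{defn}\label{def:adm}
Let $0\le u\in L^1_s$. The \emph{positivity set} $\Pos(u)$ is the open set of points that have a neighbourhood on which the essential infimum of $u$ is positive. We call $u$ \emph{admissible} if $u=0$ a.e. outside $\Pos(u)$ and $p:=\Ls u$ belongs to $H^1_{loc}(\Pos(u))$.
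\end{defn}

The pressure $p$ is always regarded as a function on $\Pos(u)$. Since $H^1_{loc}\subset L^q_{loc}$, \eqref{eq:mean} shows that an admissible $u$ is continuous in $\Pos(u)$. We set $u=0$ at all other points. Then $u$ is lower semicontinuous and $\Pos(u)=\{u>0\}$. The flux, the dissipation measure and the dissipation are
\[
J(u):=-u^n\nabla p\,\chi_{\Pos(u)},\qquad \mu_u:=u^n|\nabla p|^2\chi_{\Pos(u)}\dd x,\qquad\Dis(u):=\mu_u(\R^2).
\]
They satisfy
\begin{equation}\label{eq:fluxbound}
\|J(u)\|_{L^1}^2\le\Dis(u)\int u^n .
\end{equation}
For $x_0\notin\Pos(u)$, the \emph{stress intensity factor} $K(u,x_0)$ is the supremum of all $\kappa\ge0$ such that, for some unit vector $e$,
\[
u(x_0+x)\ge\kappa\,(x\cdot e)_+^s+o(|x|^s)\qquad\hbox{as }x\to0 .
\]
This is the usual quantity at a regular point of the front. Statements about $K(u,\cdot)$ always refer to points outside $\Pos(u)$. If $v(x)=a\,u(x_0+rx)$, then $v$ has pressure $ar^{2s}p(x_0+rx)$, and
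\begin{equation}\label{eq:scaling}
K(v,x)=ar^sK(u,x_0+rx),\qquad \mu_v(E)=a^{n+2}r^{4s}\mu_u(x_0+rE).
\end{equation}

The following Hardy inequality of weak type will relate the toughness to the surface energy.

\begin{lemma}\label{lem:hardy}
If $w\in H^s(\R^2)$ vanishes in $\{x_1<0\}$ and $\kappa>0$, then
\[
[w]^2\ge\Gamma(1+s)^2\kappa^2\,\big|\{x_1>0,\ w\ge\kappa x_1^s\}\big| .
\]
\end{lemma}

\begin{proof}
We can approximate $w$, in $H^s$ and a.e., by functions in $C_c^\infty(\{x_1>0\})$. By Fatou's lemma it suffices to bound the measure of $\{w>\kappa(x_1)_+^s\}$ for such functions and all $\kappa$. Since $|\xi|\ge|\xi_1|$, we may work on each horizontal line.

Let then $w\in C_c^\infty(0,\infty)$, $z=w-\kappa x_+^s$ and $N=\{z>0\}$. The Marchaud derivative
\[
Df(x)=\frac{s}{\Gamma(1-s)}\int_0^\infty\frac{f(x)-f(x-t)}{t^{1+s}}\dd t
\]
has symbol $(i\xi)^s$, and $Dx_+^s=\Gamma(1+s)$ for $x>0$. We have $Dz\ge Dz_+$ on $N$, $Dz_+\le0$ outside $N$, and $\int_\R Dz_+=0$. Hence $\int_NDz\ge0$, that is, $\int_NDw\ge\Gamma(1+s)\kappa|N|$. The Cauchy--Schwarz inequality concludes the proof.
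\end{proof}

The last two lemmas serve to pass to the limit in evolutions. The first is a version of Helly's theorem; compare \cite{DT}.

\begin{lemma}\label{lem:helly}
Let $\Omega_j(t)$, $t>0$, be nondecreasing families of open sets containing an open set $\Omega_0$. There are a subsequence and open sets $\Omega(t)\supset\Omega_0$, with $\Omega(t)=\bigcup_{0<t'<t}\Omega(t')$, such that:
\begin{enumerate}
\item[(a)] every compact subset of $\Omega(t)$ lies in $\Omega_j(t)$ for large $j$;
\item[(b)] for all but countably many $t$, every open set that lies in $\Omega_j(t)$ for infinitely many $j$ lies in $\Omega(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each disc $B$ with rational centre and radius let $T_j(B)=\inf\{t:\overline B\subset\Omega_j(t)\}$. Along a subsequence, $T_j(B)\to T(B)\in[0,\infty]$ for all $B$. Define $\Omega(t)=\bigcup\{B:T(B)<t\}$. Then (a) holds, and (b) holds whenever $t$ is not one of the numbers $T(B)$.
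\end{proof}

\begin{lemma}\label{lem:select}
Let $D_j\ge0$ be bounded in $L^1(0,T)$ and let $a_j$ be bounded in $L^2(0,T)$. Suppose that, for a.e. $t$, $a_j(t)\to a(t)$ along every subsequence on which $D_j(t)$ is bounded. Then $a$ is measurable and $a_j\to a$ in $L^1(0,T)$.
\end{lemma}

\begin{proof}
By Fatou's lemma, $D=\liminf D_j$ is finite a.e. If $j_k(t)$ is the $k$-th index with $D_j(t)<D(t)+1$, then $a(t)=\lim_ka_{j_k(t)}(t)$, so $a$ is measurable. For each $M$ we have $(a_j-a)\chi_{\{D_j\le M\}}\to0$ a.e. and $|\{D_j>M\}|\le C/M$. Thus $a_j\to a$ in measure, and therefore in $L^1$.
\end{proof}

\section{\bf Existence of a weak solution}\label{sec:existence}

We fix $K_c>0$ and define the surface energy per unit area
\[
G:=\tfrac12\,\Gamma(1+s)^2K_c^2 .
\]
The data are an open set $\Omega_0\subset\R^2$ of finite measure and functions
\begin{equation}\label{eq:data}
u_0\in\X(\Omega_0),\qquad Q\in L^2_{loc}([0,\infty);H^s(\R^2))\ \hbox{ with }Q(t)\in\X(\Omega_0)\hbox{ for a.e. }t.
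\end{equation}

\begin{defn}\label{def:weak}
A pair $(u,\Omega)$ is a \emph{weak solution} of \eqref{eq:prob} if the following conditions hold.
\begin{enumerate}
\item The sets $\Omega(t)$ are open, of finite measure and nondecreasing in $t$, with $\Omega(0)=\Omega_0$. The map $u:[0,\infty)\to H^s$ is weakly continuous, and $u(t)\in\X(\Omega(t))$ for all $t$.
\item For a.e. $t$, $u(t)$ is admissible and $\Pos(u(t))\subset\Omega(t)$. Moreover $\Dis(u)\in L^1_{loc}([0,\infty))$, and for all $t\ge0$ and $\vf\in C_c^\infty(\R^2)$
\begin{equation}\label{eq:weak}
\int u(t)\vf=\int u_0\vf+\int_0^t\!\!\int\big(J(u)\cdot\nabla\vf+Q\vf\big).
\end{equation}
\item {\sl Toughness condition.} For a.e. $t$ there is a set $Z(t)$ with $\mathcal H^1(Z(t))=0$ such that
\[
K(u(t),\cdot)\le K_c\ \hbox{ in }\R^2\setminus Z(t),\qquad K(u(t),\cdot)=0\ \hbox{ in }\Omega(t)\setminus Z(t).
\]
\item {\sl Griffith's energy inequality.} For all $t\ge0$,
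\begin{equation}\label{eq:energy}
\frac12[u(t)]^2+G|\Omega(t)|+\int_0^t\Dis(u)\le\frac12[u_0]^2+G|\Omega_0|+\int_0^t\langle u,Q\rangle .
\end{equation}
\end{enumerate}
\end{defn}

By \eqref{eq:fluxbound} we can let $\vf\to1$ in \eqref{eq:weak}. Thus every weak solution satisfies the mass balance
\begin{equation}\label{eq:mass}
\int u(t)=\int u_0+\int_0^t\!\!\int Q .
\end{equation}

\begin{theor}\label{th:main}
Let $s\in(0,1)$, $K_c>0$, and let $n$ satisfy \eqref{eq:range}. For every open set $\Omega_0$ of finite measure and all $u_0$, $Q$ as in \eqref{eq:data}, Problem \eqref{eq:prob} has a weak solution on $[0,\infty)$. The exceptional sets $Z(t)$ are empty if $n<2$, and have Hausdorff dimension at most $s(n-2)<1$ if $n\ge2$.
\end{theor}

\noindent{\bf Remark on the notion of solution.}
The second condition in (3) concerns places where the faces of an existing crack have closed. No toughness acts there.

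To see the meaning of (4), consider a regular solution with $\Pos(u(t))=\Omega(t)$. A formal domain variation, with the boundary term of the Pohozaev identity \cite{RS}, gives
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12[u]^2=-\Dis(u)+\langle u,Q\rangle-\frac{\Gamma(1+s)^2}{2}\int_{\partial\Omega(t)}K^2V\dd\mathcal H^1 .
\]
Then \eqref{eq:energy} reads $\int_0^t\int_{\partial\Omega}(K_c^2-K^2)V\le0$. Since $K\le K_c$ and $V\ge0$, this is the condition $(K_c-K)V=0$. This computation is only a motivation and is not used in the proofs. The next result checks rigorously that Definition \ref{def:weak} gives the correct threshold for propagation.

\begin{prop}\label{prop:penny}
Let $Q=0$, $\Omega_0=B_R$ and $u_0=k(R^2-|x|^2)^s_+$ with $k>0$. Let $K_0=k(2R)^s$ be its stress intensity factor, and let $(u,\Omega)$ be any weak solution. If $K_0\le K_c$, then $u(t)=u_0$ and $|\Omega(t)|=|\Omega_0|$ for all $t$. If $K_0>K_c$, then $|\Omega(t)|>|\Omega_0|$ for all $t>0$.
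\end{prop}

\begin{proof}
Put $A=|\Omega(t)|$ and $A_0=|\Omega_0|$. If $v\in\X(B_R)$ has the same mass as $u_0$, then $\langle u_0,v-u_0\rangle=0$ by \eqref{eq:getoor}. So $u_0$ is the unique minimizer of $[v]$ among such functions. By \eqref{eq:energy} and \eqref{eq:mass}, $A=A_0$ implies $u=u_0$ on $[0,t]$. When $K_0>K_c$ and $t>0$, this contradicts the toughness condition.

Let $K_0\le K_c$. From \eqref{eq:getoor},
\[
E_0:=\frac12[u_0]^2=\frac{\Gamma(1+s)^2K_0^2A_0}{2(1+s)}\le\frac{GA_0}{1+s}.
\]
Symmetric decreasing rearrangement does not increase $[\,\cdot\,]$, see \cite{AL}. The minimality above, applied in the disc of area $A$, gives $\frac12[u(t)]^2\ge E_0(A_0/A)^{1+s}$. If $A>A_0$, strict convexity shows that this exceeds $E_0-G(A-A_0)$, which contradicts \eqref{eq:energy}.
\end{proof}

\section{\bf Approximate problem: cracks with a fluid lag}\label{sec:lag}

Fix $\sigma\ge0$. In the model with lag, the amount of fluid per unit area is a new unknown $\rho$, and the absolute pressure $p+\sigma$ vanishes where the crack is not full:
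\[
\partial_t\rho-\div(u^n\nabla p)=Q,\qquad 0\le\rho\le u,\qquad p+\sigma\ge0,\qquad(p+\sigma)(u-\rho)=0 .
\]
This is a cavitation model of Elrod--Adams type; compare \cite{MS}. The elastic energy is
\[
\En(u):=\frac12[u]^2+\sigma\int u .
\]
We call a pair $(u,\Omega)$ \emph{$\sigma$-stable} if $|\Omega|<\infty$, $u\in\X(\Omega)$, and no further opening lowers the total energy. That is,
\begin{equation}\label{eq:stable}
\langle u,w\rangle+\frac12[w]^2+\sigma\int w+G\,|\{w>0\}\setminus\Omega|\ge0
\end{equation}
for all $0\le w\in H^s$ with $|\{w>0\}|<\infty$. We shall see in Lemma \ref{lem:tip} that this implies $K\le K_c$ at every point.

\begin{theor}\label{th:lag}
Let $\sigma\ge0$, $0<n<2/(1-s)$, and assume \eqref{eq:data}. There are nondecreasing open sets $\Omega(t)\supset\Omega_0$, a function $u\in L^\infty_{loc}([0,\infty);H^s)$ and a weakly continuous $\rho:[0,\infty)\to L^2$ such that, for a.e. $t$:
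\begin{enumerate}
\item $u(t)$ is admissible, $\Pos(u(t))\subset\Omega(t)$, and $(u(t),\Omega(t))$ is $\sigma$-stable;
\item $0\le\rho\le u$, and in $\Pos(u(t))$ we have $p+\sigma\ge0$ and $(p+\sigma)(u-\rho)=0$;
\item \eqref{eq:energy} holds with the term $\sigma\int(u(t)-\rho(t))$ added to its left-hand side.
\end{enumerate}
Moreover, \eqref{eq:weak} holds for all $t$ with $\rho(t)$ in place of $u(t)$ on the left-hand side.
\end{theor}

\subsection{A lower bound for stable pairs}

Fix a radial function $0\le\eta\in C_c^\infty(B_3\setminus\overline B_2)$ with $\int\eta=1$, and let $\eta_r=r^{-2}\eta(\cdot/r)$. The following is a nonlocal version of \cite[Lemma 3.2]{AC}.

\begin{lemma}\label{lem:AC}
There are $c,C>0$, depending only on $s$, such that every $\sigma$-stable pair satisfies
\begin{equation}\label{eq:AC}
u\ge c\,\eta_r*u(x)-C(K_cr^s+\sigma r^{2s})\qquad\hbox{a.e. in }B_{r/2}(x)
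\end{equation}
for all $x\in\R^2$ and $r>0$. In particular, $u=0$ a.e. outside $\Pos(u)$.
\end{lemma}

\begin{proof}
The function $r^{-s}u(x+r\,\cdot)$, with the rescaled set, is $\sigma r^s$-stable. So we may take $x=0$ and $r=1$. Let $T=\eta*u(0)$. There is $c_1>0$ such that
\[
c_s\int_{|z|>2}\frac{u(z)}{|y-z|^{2+2s}}\dd z\ge c_1T\qquad\hbox{for }y\in B_1 .
\]
Put $k=(c_1T-\sigma)/\gamma_s$. If $k\le CK_c$ there is nothing to prove. Otherwise let $\psi=k(1-|y|^2)_+^s$ and $w=(\psi-u)_+$. Since $u=\psi-w+(u-\psi)_+$, \eqref{eq:disjoint} and \eqref{eq:getoor} give
\[
\langle u,w\rangle\le(\gamma_sk-c_1T)\int w-[w]^2=-\sigma\int w-[w]^2 .
\]
By \eqref{eq:stable}, $[w]^2\le2G|N|$ with $N=\{w>0\}\setminus\Omega$. On $N$ we have $w=\psi$. Keeping in $[w]^2$ only the interaction of $B_1$ with its complement, we find
\[
[w]^2\ge c\int_{B_1}\frac{w^2}{(1-|y|^2)^{2s}}\dd y\ge ck^2|N| .
\]
If $C$ is large, it follows that $|N|=0$ and $w=0$. Thus $u\ge\psi$, which gives \eqref{eq:AC}. Letting $r\to0$ in \eqref{eq:AC}, we see that every Lebesgue point at which $u$ is positive lies in $\Pos(u)$.
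\end{proof}

\subsection{The time-discrete scheme and its energy estimate}

\leavevmode

\smallskip
\noindent{\sc Crack step.} Let $\Omega$ be open with finite measure and let $w\in\X(\Omega)$. We minimize
\[
\En(v)+G|\{v>0\}\setminus\Omega|
\]
among $v\in H^s$ with $v\ge w$ and $|\{v>0\}|<\infty$. A minimizing sequence is bounded in $H^s$, so a subsequence converges weakly and a.e. By Fatou's lemma its limit $u$ is a minimizer. The pair $(u,\Omega\cup\{u>0\})$ is $\sigma$-stable. By Lemma \ref{lem:AC}, this set agrees a.e. with the open set $\Omega'=\Omega\cup\Pos(u)$. Hence $(u,\Omega')$ is $\sigma$-stable, and
\begin{equation}\label{eq:crackstep}
u\ge w,\qquad \En(u)+G|\Omega'|\le\En(w)+G|\Omega| .
\end{equation}

Fix a time step $\tau\in(0,1)$ and put $Q^k=\int_{(k-1)\tau}^{k\tau}Q\dd t$. We start from $\rho^0=u_0$ and from the pair $(u^0,\Omega^0)$ given by the crack step applied to $(u_0,\Omega_0)$.

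\smallskip
\noindent{\sc Flow step.} Suppose that $(u^{k-1},\Omega^{k-1})$ and $0\le\rho^{k-1}\le u^{k-1}$ are known. Set
\[
m^k=\min\{(u^{k-1})^n,1/\tau\}+\tau,\qquad a_k(\Pi,\vf)=\int\big(m^k\nabla\Pi\cdot\nabla\vf+\tau\,\Pi\vf\big),
\]
and, for $w\in L^2$,
\[
\Psi(w)=\max_{0\le\Pi\in H^1}\Big\{\int\Pi\,(\rho^{k-1}+Q^k-w)-\frac\tau2\,a_k(\Pi,\Pi)\Big\}.
\]
The maximizer $\Pi$ is unique and is a Lipschitz function of $w$. So $\Psi$ is nonnegative, convex and $C^1$, with gradient $-\Pi$. Let $w^k$ minimize $\En+\Psi$ on $\X(\Omega^{k-1})$, and let $\Pi^k$ be the corresponding maximizer. Then
\begin{equation}\label{eq:VI}
\langle w^k,v-w^k\rangle+\int(\sigma-\Pi^k)(v-w^k)\ge0\qquad\hbox{for all }v\in\X(\Omega^{k-1}).
\end{equation}

Put $f=\rho^{k-1}+Q^k-w^k$. The functional $\lambda(\vf)=\tau a_k(\Pi^k,\vf)-\int f\vf$ is nonnegative and vanishes at $\Pi^k$. We recall the proof of the Lewy--Stampacchia inequality $\lambda\le f_-$. For $0\le\vf\in H^1$ and $\theta>0$ let $z=(\vf-\Pi^k/\theta)_+$. Since $0\le\vf-z\le\Pi^k/\theta$, we have $\lambda(\vf)=\lambda(z)$. Moreover,
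\[
a_k(\Pi^k,z)=\theta\big(a_k(\vf,z)-a_k(z,z)\big)\le\theta\,a_k(\vf,\vf).
\]
Letting $\theta\to0$ gives $\lambda(\vf)\le\int f_-\vf$. Thus $\lambda$ is a function with $0\le\lambda\le f_-\le w^k$. We set $\rho^k=w^k-\lambda$ and obtain
\begin{gather}
0\le\rho^k\le w^k,\qquad\Pi^k(w^k-\rho^k)=0,\label{eq:compl}\\
\int(\rho^k-\rho^{k-1}-Q^k)\vf+\tau a_k(\Pi^k,\vf)=0\qquad\hbox{for all }\vf\in H^1.\label{eq:disc}
\end{gather}
Finally, $(u^k,\Omega^k)$ is the result of the crack step applied to $(w^k,\Omega^{k-1})$.

\smallskip
\noindent{\sc Energy estimate.} Take $v=u^{k-1}+Q^k$ in \eqref{eq:VI}. By \eqref{eq:compl} and \eqref{eq:disc},
\begin{align*}
\En(v)-\En(w^k)-\frac12[v-w^k]^2&\ge\int\Pi^k(v-w^k)\\
&\ge\int\Pi^k(\rho^{k-1}+Q^k-\rho^k)=\tau a_k(\Pi^k,\Pi^k).
\end{align*}
With $\mathscr F^k=\En(u^k)+G|\Omega^k|$, this and \eqref{eq:crackstep} give
\begin{multline}\label{eq:discenergy}
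\mathscr F^k+\tau a_k(\Pi^k,\Pi^k)+\frac12[u^{k-1}+Q^k-w^k]^2\\
\le\mathscr F^{k-1}+\langle u^{k-1},Q^k\rangle+\sigma\int Q^k+\frac12[Q^k]^2 .
\end{multline}
Also $\mathscr F^0\le\En(u_0)+G|\Omega_0|$, and $\sum_{k\tau\le T}[Q^k]^2\le\tau\int_0^T[Q]^2$.

For $t\in((k-1)\tau,k\tau]$ we set $(u_\tau,\Omega_\tau)=(u^{k-1},\Omega^{k-1})$ and
\begin{gather*}
(w_\tau,\rho_\tau,\Pi_\tau,m_\tau)=(w^k,\rho^k,\Pi^k,m^k),\\
D_\tau=a_k(\Pi^k,\Pi^k),\qquad J_\tau=-m_\tau\nabla\Pi_\tau .
\end{gather*}
By \eqref{eq:discenergy} and Gronwall's lemma,
\begin{equation}\label{eq:bounds}
\sup_{t\le T}\big([u_\tau]+[w_\tau]+|\Omega_\tau|\big)+\int_0^TD_\tau+\frac1\tau\int_0^T[u_\tau-w_\tau]^2\le C(T).
\end{equation}

\subsection{Passage to the limit: Proof of Theorem \ref{th:lag}}

Let $\tau\to0$ along $\tau=2^{-j}$. By \eqref{eq:bounds}, $u_\tau(t)-w_\tau(t)\to0$ in $H^s$ for a.e. $t$. On bounded time intervals, $\rho_\tau$ is bounded in $L^2(\R^2)$, $\|J_\tau\|^2_{L^1(B_R)}\le C_RD_\tau$, and $\tau\Pi_\tau\to0$ in $L^2$ of space and time. By \eqref{eq:disc} and the Arzel\`a--Ascoli theorem, along a subsequence $\rho_\tau(t)\wto\rho(t)$ in $L^2$ for all $t$, and $\rho$ is weakly continuous. Lemma \ref{lem:helly} provides the sets $\Omega(t)$, and $|\Omega(t)|\le\liminf|\Omega_\tau(t)|$.

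Fix $t$ outside a null set, and omit it from the notation. Take any subsequence along which $D_\tau$ is bounded and $u_\tau\wto v$ in $H^s$. Then also $w_\tau\wto v$, and $v\ge\rho\ge0$.

\smallskip
\noindent{\sc Step 1.} \emph{The pair $(v,\Omega)$ has properties {\rm(1)} and {\rm(2)}.}
Inequality \eqref{eq:AC} passes to the limit, so $v=0$ a.e. outside $\Pos(v)$. Let $x\in\Pos(v)$. By \eqref{eq:AC} with $r$ small, there is a disc $B$ around $x$ on which $u_\tau\ge c>0$ for all small $\tau$. Hence $B\subset\Pos(u_\tau)\subset\Omega_\tau$, and $B\subset\Omega$ by Lemma \ref{lem:helly}(b). Thus $\Pos(v)\subset\Omega$. By Lemma \ref{lem:helly}(a), \eqref{eq:stable} passes to the limit, and $(v,\Omega)$ is $\sigma$-stable.

By \eqref{eq:VI}, $\Ls w_\tau\ge-\sigma$ in $B$. For small $r$, \eqref{eq:mean} then gives $w_\tau\ge\mathsf P_r*w_\tau-C\sigma r^{2s}$ in $B_r(x)$. Since $\mathsf P_r*w_\tau\to\mathsf P_r*v$ locally uniformly, we can fix $r$ so that $w_\tau\ge c/2$ in $B_r(x)$ for all small $\tau$. Variations of both signs are then allowed in \eqref{eq:VI}, so
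\[
\Pi_\tau=\Ls w_\tau+\sigma\qquad\hbox{in }B_r(x).
\]
On this disc $m_\tau$ is bounded below, and so $\nabla\Pi_\tau$ is bounded in $L^2$. Therefore $\Pi_\tau\to\Ls v+\sigma$ weakly in $H^1(B_r(x))$ and strongly in $L^2(B_r(x))$. Hence $v$ is admissible, and (2) follows from \eqref{eq:compl}.

\smallskip
\noindent{\sc Step 2.} \emph{Flux and dissipation.}
Since $n<2/(1-s)$, we have $\sqrt{m_\tau}\to v^{n/2}$ in $L^2_{loc}$. The fields $\sqrt{m_\tau}\nabla\Pi_\tau$ are bounded in $L^2$. By Step 1, each of their weak limits equals $v^{n/2}\nabla\Ls v$ on $\Pos(v)$. As $v=0$ outside $\Pos(v)$, we conclude that
\[
J_\tau\to J(v)\ \hbox{ in the sense of distributions},\qquad\Dis(v)\le\liminf D_\tau .
\]

\smallskip
\noindent{\sc Step 3.} \emph{The limit $v$ does not depend on the subsequence.}
We show that $v$ minimizes the strictly convex functional $\En$ among $z\in\X(\Omega)$ with $z\ge\rho$. Testing \eqref{eq:stable} with $\theta(z-v)_+$ and letting $\theta\to0$ gives
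\[
\langle v,(z-v)_+\rangle+\sigma\int(z-v)_+\ge0 .
\]
Next let $w=(v-z)_+$, so that $0\le w\le v-\rho$. The functions $w_r=\min\{w,(\eta_r*v-r^{s/2})_+\}$ are bounded in $H^s$ and tend to $w$ a.e. as $r\to0$. For small $r$, \eqref{eq:AC} shows that the compact set $\{\eta_r*v\ge r^{s/2}\}$ lies in $\Pos(v)$. So, by (2),
\[
\langle v,w_r\rangle+\sigma\int w_r=\int_{\Pos(v)}(\Ls v+\sigma)\,w_r=0 .
\]
Letting $r\to0$, we get $\langle v,w\rangle+\sigma\int w=0$. Hence $\langle v,z-v\rangle+\sigma\int(z-v)\ge0$, as required.

\smallskip
\noindent{\sc Step 4.} \emph{Conclusion.}
Call this minimizer $u(t)$. It is defined for a.e. $t$, because $\liminf D_\tau(t)<\infty$ a.e. Lemma \ref{lem:select} applies to the functions $\int u_\tau\vf$, $\int J_\tau\cdot\nabla\vf$ and $\langle u_\tau,Q\rangle$ of $t$. It shows that $u$ is measurable. So are $J(u)$ and $\Dis(u)$, since $\nabla p=\lim_{r\to0}\nabla\Ls(\eta_r*u)$ a.e. on $\{u>0\}$. Summing \eqref{eq:disc} and passing to the limit gives \eqref{eq:weak} for $\rho$. Summing \eqref{eq:discenergy} and using Step 2 and Fatou's lemma, we get for a.e. $t$
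\[
\En(u(t))+G|\Omega(t)|+\int_0^t\Dis(u)\le\En(u_0)+G|\Omega_0|+\int_0^t\Big(\langle u,Q\rangle+\sigma\int Q\Big).
\]
By \eqref{eq:fluxbound}, $\rho$ satisfies the mass balance \eqref{eq:mass}. Subtracting $\sigma$ times this balance gives (3). \qed

\section{\bf Conformal barriers}\label{sec:barriers}

From now on we assume \eqref{eq:range}, which implies $n<4$. We identify $\R^2$ with $\C$ and write $z=z_1+iz_2$ for points of the crack plane. Points of the half-plane $\HH=\{\Re\zeta>0\}$ used as parameters are written $\zeta=x+iy$.

\subsection{An exact inequality}

\begin{lemma}\label{lem:conformal}
Let $F:\HH\to\C$ be holomorphic and injective. Set $\phi=\Re F^{-1}$ in $F(\HH)$ and $\phi=0$ elsewhere. If $\phi(z)\le C(1+|z|)$, then $\Ls\phi^s\le0$ in $F(\HH)$.
\end{lemma}

\begin{proof}
Fix $\zeta_0=x_0+iy_0\in\HH$, and let $\Phi(\omega)=F\big(iy_0+x_0\frac{1+\omega}{1-\omega}\big)$ for $|\omega|<1$. After a similarity of the $z$-plane and division of $\phi$ by $x_0$, we may assume that
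\[
\Phi(\omega)=\omega+O(\omega^2),\qquad\phi(\Phi(\omega))=\frac{1-|\omega|^2}{|1-\omega|^2}.
\]
We must show that $\Ls\phi^s(0)\le0$. The function
\[
h(\omega)=(1-\omega)^{-s}\,\Phi'(\omega)\Big(\frac{\omega}{\Phi(\omega)}\Big)^{1+s}=1+\sum_{k\ge1}h_k\omega^k
\]
is holomorphic in the unit disc. Define
\begin{gather*}
b_k=\int_0^1(1-t)^st^{k-1-s}\dd t>0\qquad(k\ge1),\\
b_0=\lim_{\delta\to0}\Big(\int_\delta^1(1-t)^st^{-1-s}\dd t-\frac{\delta^{-s}}{s}\Big).
\end{gather*}

Let $E_r=\Phi(B_r)$. The symmetric difference of $E_r$ and $B_r$ has area $O(r^3)$, and on it $|\phi^s-1|\,|z|^{-2-2s}=O(r^{-1-2s})$. So the principal value can be computed by removing $E_r$. By the divergence theorem,
\[
\int_{\C\setminus E_r}\frac{\dd z}{|z|^{2+2s}}=\frac1{2s}\int_0^{2\pi}\Big(|\Phi|^{-2s}\Re\frac{\omega\Phi'}{\Phi}\Big)\Big|_{\omega=re^{i\theta}}\dd\theta=\frac\pi s\,r^{-2s}\big(1+O(r^2)\big).
\]
A change of variables gives
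\[
\int_{\C\setminus E_r}\frac{\phi^s}{|z|^{2+2s}}\dd z=\int_{r<|\omega|<1}\frac{(1-|\omega|^2)^s}{|\omega|^{2+2s}}\,|h(\omega)|^2\dd\omega ,
\]
where $\mathrm dz$ and $\mathrm d\omega$ denote area. We subtract, use Parseval's identity on circles and let $r\to0$. The result is
\begin{equation}\label{eq:quadratic}
-\Ls\phi^s(0)=\pi c_s\Big(b_0+\sum_{k\ge1}b_k|h_k|^2\Big).
\end{equation}

On the segment $(0,1)$ we have $(1-t)^st^{-1-s}h(t)=-\frac1s(\Phi^{-s})'(t)$. The growth assumption gives $|\Phi(t)|\to\infty$ as $t\to1$, while $\Phi(\delta)^{-s}=\delta^{-s}+O(\delta^{1-s})$ as $\delta\to0$. Integrating, we find
\[
b_0+\int_0^1(1-t)^st^{-1-s}(h(t)-1)\dd t=0 .
\]
In particular $-b_0\le\sum_{k\ge1}b_k|h_k|$. The same identity for the map $\Phi(\omega)=\omega/(1-\omega)$, for which all $h_k$ equal $1$, gives $-b_0=\sum_{k\ge1}b_k$. Therefore
\[
\sum_{k\ge1}b_k|h_k|^2\ge\sum_{k\ge1}b_k(2|h_k|-1)\ge-b_0 ,
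\]
and the right-hand side of \eqref{eq:quadratic} is nonnegative.
\end{proof}

\subsection{A family of strict subsolutions}\label{ss:family}

By \eqref{eq:range} we can fix $b\in(0,s)$ with
\begin{equation}\label{eq:b}
4b\le1+2s-sn,\qquad6b\le s(4-n).
\end{equation}
Let $0<\kappa'<\kappa$ and $0<\eps\le1/10$. The function
\[
g(v)=\kappa'v+(\kappa-\kappa')\int_0^v\frac{t^{b/s}}{1+t^{b/s}}\dd t,\qquad v\ge0,
\]
is increasing, convex and Lipschitz. It satisfies $\kappa'v\le g(v)\le\kappa v$, and $g''(v)\ge cv^{b/s-1}$ for bounded $v$. Our basic map is
\[
F_0(\zeta)=\zeta+\eps\Big(\frac12-\frac1{1+\zeta}\Big).
\]
It vanishes at a point $\zeta_*\in(0,1)$, and in $\overline\HH$ it satisfies
\begin{equation}\label{eq:F0}
\Re F_0(\zeta)\ge x-\frac\eps2,\qquad\quad\Re F_0(\zeta)\ge x+\frac\eps4\quad\hbox{if }|\zeta|\ge4 .
\end{equation}

Notches are added as follows. Given $\delta\in(0,1]$ and a compactly supported measure $\nu\ge0$ on $\R$ of mass $m\le1$, we set
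\begin{equation}\label{eq:F}
f(\zeta)=1+\int_\R\frac{\dd\nu(t)}{\zeta+\delta-it},\qquad F(\zeta)=1+\int_1^\zeta F_0'\,f^{-1/2}.
\end{equation}
These functions are holomorphic in $\{x>-\delta\}$, and $\nu=0$ gives $F=F_0$. We use the notation
\begin{gather*}
\Lambda(\zeta)=\frac{|f(\zeta)|}{x},\qquad\ell(\zeta)=x\,|f(\zeta)|^{-1/2},\\
\Delta_\zeta=B_{x/2}(\zeta),\qquad U_R=F(\HH\cap B_R).
\end{gather*}
With $\phi$ as in Lemma \ref{lem:conformal}, the barrier is $\psi:=g(\phi^s)$.

\begin{lemma}\label{lem:family}
The following hold, with constants independent of $\nu$ and $\delta$.
\begin{enumerate}
\item[(a)] In $\overline\HH$, the map $F$ is injective, $|F'|\le1+\eps$, $|F'|\le2\Re F'$ and $|F(\zeta)|\ge c|\zeta|-C$. The function $Y_\nu(y)=\Im F(iy)$ is strictly increasing, and $|Y_\nu(y)|\ge c|y|-C$.
\item[(b)] $F\to F_0$ as $m\to0$, uniformly on bounded subsets of $\overline\HH$ and uniformly in $\nu$ and $\delta$.
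\item[(c)] $\Lambda$ is nonincreasing in $x$. On $\Delta_\zeta$, $\Lambda$ is comparable to $\Lambda(\zeta)$, and the map $|f(\zeta)|^{1/2}F$ is bi-Lipschitz. In particular $F(\Delta_\zeta)\supset B_{c\ell(\zeta)}(F(\zeta))$.
\item[(d)] For $0<x\le12$,
\begin{gather}
x^{2-sn}\Lambda\le Cx^{2b}\Lambda^{2(s-b)},\label{eq:interp}\\
-\Ls\psi(F(\zeta))\ge c\,x^b\Lambda^s\ge c\,x^{b-s}.\label{eq:strict}
\end{gather}
\item[(e)] For $|z|\le10$ and $R$ large, $\int_{\C\setminus U_R}\psi(z')\,|z-z'|^{-2-2s}\dd z'\le CR^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Re f\ge1$, $|f-1|\le m/x$ and $|F_0'-1|\le\eps$. So $|F'|\le1+\eps$ and $|\arg F'|\le\pi/3$. Integrating $\Re F'$ along segments shows that $F$ is injective. For $x\ge1$ we have $\Re F'\ge c$. Hence $|F(\zeta+1)-1|\ge c|\zeta|$ and $|\Im F(1+iy)|\ge c|y|$. Since $|F(\zeta+1)-F(\zeta)|\le2$, (a) follows. It implies $\phi(z)\le C(1+|z|)$, and also (e).

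For (b), integrate the bound $|F'-F_0'|\le C\min\{1,m/x\}$ from $1$ to $1+iy$, and then horizontally.

The Schwarz--Pick lemma for $f:\HH\to\HH$ gives $|f'|\le|f|/x$. This proves the statements on $\Lambda$ in (c), and shows that $|f|$ is comparable to $|f(\zeta)|$ on $\Delta_\zeta$. The bi-Lipschitz property then follows from $|F'|\le2\Re F'$.

For $x\le12$ we have $1/x\le\Lambda\le13/x^2$. Both sides of \eqref{eq:interp} are powers of $\Lambda$, so it suffices to check these two extreme values. They give the two conditions in \eqref{eq:b}.

Finally, let $v=\phi^s$ and $z=F(\zeta)$. By Lemma \ref{lem:conformal},
\[
-\Ls\psi(z)\ge c_s\int\frac{g(v(z'))-g(v(z))-g'(v(z))(v(z')-v(z))}{|z-z'|^{2+2s}}\dd z' .
\]
The numerator is nonnegative. It is at least $cx^{s+b}$ on $F(B_{x/8}(\zeta+x/4))$. By (c), this set has area at least $c\ell^2$ and lies within distance $C\ell$ of $z$. Since $x^s\ell^{-2s}=\Lambda^s$, we obtain \eqref{eq:strict}.
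\end{proof}

\subsection{Stability bounds the stress intensity factor}

The first application needs no notches.

\begin{lemma}\label{lem:tip}
Let $(u,\Omega)$ be $\sigma$-stable, with $u$ admissible and $\Omega$ open. Then $K(u,\cdot)\le K_c$ everywhere, and $K(u,\cdot)=0$ in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $0\notin\Pos(u)$ and $K(u,0)>\kappa>\kappa'>K_c$. Take the barrier with $\nu=0$ and $\eps$ small. The map
\[
T(\zeta)=\zeta+\eps\Big(\frac12-\frac1{1+|x|+iy}\Big)
\]
extends $F_0$ to $\C$ and differs from the identity by an $\eps$-Lipschitz map. Since $\psi\circ T=g(x_+^s)$, we have $\psi\in H^s_{loc}$.

Fix $R$ large. The function $u_r=r^{-s}u(r\,\cdot)$, with the set $\Omega/r$, is $\sigma r^s$-stable. After a rotation, $u_r\ge\kappa z_1^s$ on any given compact subset of $\HH$ when $r$ is small. By \eqref{eq:F0}, this gives $u_r\ge\psi$ on $U_R\setminus U_4$. So $w=(\psi-u_r)_+\chi_{U_R}$ belongs to $H^s$ and vanishes outside $U_4$. By \eqref{eq:strict}, $\langle\psi,w\rangle\le-c\int w$; to justify this, translate $w$ slightly to the right and mollify. Now write
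\[
u_r=\psi-w-(\psi-u_r)_+\chi_{\C\setminus U_R}+(u_r-\psi)_+ .
\]
By \eqref{eq:disjoint} and Lemma \ref{lem:family}(e),
\[
\langle u_r,w\rangle\le(CR^{-s}-c)\int w-[w]^2\le-\sigma r^s\int w-[w]^2
\]
for $R$ large and $r$ small. Stability gives
\[
[w]^2\le2G|N|=\Gamma(1+s)^2K_c^2|N|,\qquad N=\{w>0\}\setminus(\Omega/r).
\]
On $N$ we have $w=\psi\ge\kappa'\phi^s$. Lemma \ref{lem:hardy}, applied to $w\circ T$, yields
\[
[w]^2\ge(1-C\eps)\,\Gamma(1+s)^2\kappa'^2|N| ,
\]
where $C$ depends only on $s$. For small $\eps$ it follows that $|N|=0$ and $w=0$. Thus $u_r\ge\psi$ near $0=F_0(\zeta_*)$, which contradicts $0\notin\Pos(u)$.

If $0\in\Omega$, then $N$ is empty for small $r$, and the same argument works for any $0<\kappa'<\kappa<K(u,0)$.
\end{proof}

\section{\bf Compactness and the toughness condition}\label{sec:compact}

\subsection{The sliding argument}

The next lemma says that if $K\le K_0$ on the front and the dissipation is small, then the front cannot hold back a profile with a larger coefficient. The pressure is assumed to be bounded below, but no constant depends on that bound.

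\begin{lemma}\label{lem:slide}
Let $0\le K_0<\kappa$. There are $\eps_0>0$ and a compact set $S$ with $B_{1/4}(1)\subset S\subset\HH$, depending only on $K_0,\kappa,s,n$, with the following property. Let $u$ be admissible, with $p$ bounded below. Assume that $K(u,\cdot)\le K_0$ in $B_{20}$ and
\[
u\ge\kappa z_1^s\ \hbox{ on }S,\qquad\mu_u(B_{20})\le\eps_0^2,\qquad\fint_{B_{1/4}(1)}p\ge-\eps_0 .
\]
Then $u\ge\eps_0$ in $B_{\eps_0}$.
\end{lemma}

\begin{proof}
Fix $\kappa'<\kappa$ and $\eps\le1/10$ with $\kappa'(1+\eps)^{-s}>K_0$, and use the barriers of Subsection \ref{ss:family}. We shall choose first $R\ge12$ large and then $\eps_0$ small. The constants $c,C$ below do not depend on $R$, $\eps_0$ or $u$. Let
\[
S=\{z_1\ge\eps/8,\ |z|\le2R\},
\]
and choose $\delta\in(0,1]$, depending on $u$, so small that
\begin{equation}\label{eq:delta}
p_-\le\eps_0^{1/2}\delta^{b-s}.
\end{equation}

\noindent{\sc Step 1.} \emph{Choice of the notches.}
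Let $\bar\mu$ be the image of $\eps_0^{-1}\mu_u|_{B_{20}}$ under the projection $z\mapsto z_2$. Its mass $m$ is at most $\eps_0$. By Lemma \ref{lem:family}(a), there is a compact interval $I$ that contains $Y_\nu^{-1}([-20,20])$ for every $\nu$. So the map
\[
\nu\mapsto(Y_\nu^{-1})_\#\bar\mu
\]
sends the set of nonnegative measures of mass $m$ on $I$ into itself. This set is convex and weakly-$*$ compact. The map is continuous: since $\delta>0$, weak-$*$ convergence of $\nu$ gives locally uniform convergence of $Y_\nu$ and of its inverse. By the Schauder--Tychonoff theorem there is $\nu$ with $(Y_\nu)_\#\nu=\bar\mu$. We use this $\nu$ in \eqref{eq:F}.

We claim that
\begin{equation}\label{eq:carleson}
\mu_u\big(F(\Delta_\zeta)+t\big)\le20\,\eps_0\,x^2\Lambda(\zeta)\qquad\hbox{if }x\ge\delta,\ |\zeta|\le8,\ 0\le t\le\eps .
\end{equation}
The set on the left lies in $B_{20}$. Since $|\partial_x\Im F|\le2\,\partial_y\Im F$, we have
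\[
Y_\nu(y'-2x')\le\Im F(x'+iy')\le Y_\nu(y'+2x').
\]
So the projection of that set lies in $Y_\nu([y-4x,y+4x])$, and its $\mu_u$-measure is at most $\eps_0\,\nu([y-4x,y+4x])$. For $x\ge\delta$, formula \eqref{eq:F} gives $\nu([y-4x,y+4x])\le20x\Re f(\zeta)$. This proves \eqref{eq:carleson}.

\smallskip
\noindent{\sc Step 2.} \emph{Sliding.}
We shall prove that
\begin{equation}\label{eq:above}
u(F(\zeta)+t)>g(x^s)\qquad\hbox{for all }\zeta\in\overline\HH,\ |\zeta|\le R,\ 0\le t\le\eps .
\end{equation}
For $\eps_0$ small, Lemma \ref{lem:family}(b) gives $|F-F_0|\le\eps/8$ for these $\zeta$. If $|\zeta|\ge4$ or $t=\eps$, then \eqref{eq:F0} shows that $F(\zeta)+t$ lies in $S$ and has real part at least $x+\eps/8$. So \eqref{eq:above} holds in these cases.

Suppose that \eqref{eq:above} fails somewhere. By lower semicontinuity, the pairs $(\zeta,t)$ at which it fails form a compact set. Choose such a pair $(\zeta_0,t)$ with $t$ maximal. Then $|\zeta_0|<4$ and $t<\eps$. Put $\tilde u=u(\cdot+t)$, $\tilde p=p(\cdot+t)$ and $z_0=F(\zeta_0)$. Applying \eqref{eq:above} for $t'>t$ and letting $t'\downarrow t$, we obtain
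\begin{equation}\label{eq:touch}
\tilde u\ge\psi\ \hbox{ in the open set }U_R,\qquad\tilde u(z_0)=\psi(z_0).
\end{equation}

Write $\zeta_0=x_0+iy_0$. If $x_0=0$, then $\tilde u(z_0)=0$. Since $F$ is conformal near $\zeta_0$, \eqref{eq:touch} gives $K(\tilde u,z_0)\ge\kappa'|F'(\zeta_0)|^{-s}>K_0$, against our assumption. Hence $x_0>0$. Let $\Lambda_0=\Lambda(\zeta_0)$, and note that $x_0^b\Lambda_0^s\ge x_0^{b-s}\ge c$.

\smallskip
\noindent{\sc Step 3.} \emph{The pressure near the contact point.}
We claim that $P=\tilde p\circ F$ satisfies
\begin{equation}\label{eq:pressure}
\Big(\fint_{\Delta_{\zeta_0}}P_-^q\Big)^{1/q}\le C\eps_0^{1/2}\,x_0^b\Lambda_0^s .
\end{equation}
If $x_0<\delta$, this follows from \eqref{eq:delta}. Otherwise consider the points $\zeta_k=x_k+iy_0$ with $x_k=(3/2)^kx_0$, for $0\le k\le N$, where $4\le x_N<6$. On $F(\Delta_{\zeta_k})$ we have $\tilde u\ge cx_k^s$, by \eqref{eq:touch}. We use the conformal invariance of the Dirichlet integral, then \eqref{eq:carleson}, \eqref{eq:interp} and the monotonicity of $\Lambda$:
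\[
\int_{\Delta_{\zeta_k}}|\nabla P|^2\le C\eps_0\,x_k^{2-sn}\Lambda(\zeta_k)\le C\eps_0\,x_k^{2b}\Lambda_0^{2(s-b)}.
\]
Let $P_k$ be the mean of $P$ on $\Delta_{\zeta_k}$. The discs $\Delta_{\zeta_k}$ and $\Delta_{\zeta_{k+1}}$ both contain $B_{x_k/4}(\zeta_k)$. So the Sobolev--Poincar\'e inequality gives
\[
\Big(\fint_{\Delta_{\zeta_0}}|P-P_N|^q\Big)^{1/q}\le C\eps_0^{1/2}\Lambda_0^{s-b}\sum_{k=0}^Nx_k^b\le C\eps_0^{1/2}x_0^b\Lambda_0^s ,
\]
where we used $\Lambda_0^{-1}\le x_0$. It remains to bound $P_N$ from below. The convex set $\{z_1>1/2\}\cap B_{20}$ lies in $S$, so $u\ge c$ there and $\nabla p$ has $L^2$ norm at most $C\eps_0$ on it. This set contains $B_{1/4}(1)$ and $F(\Delta_{\zeta_N})+t$. By the Poincar\'e inequality, $P_N\ge-C\eps_0$. This proves \eqref{eq:pressure}.

\smallskip
\noindent{\sc Step 4.} \emph{Conclusion.}
Apply \eqref{eq:mean} to $\tilde u-\psi$ at $z_0$, with a radius $r=c\,\ell(\zeta_0)$ such that $B_{2r}(z_0)\subset F(\Delta_{\zeta_0})$. All terms are continuous near $z_0$, so
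\[
0=\mathsf P_r*(\tilde u-\psi)(z_0)+\mathsf N_r*(\tilde p-\Ls\psi)(z_0).
\]
By \eqref{eq:touch} and Lemma \ref{lem:family}(e), the first term is at least $-Cr^{2s}R^{-s}$. By \eqref{eq:green}, \eqref{eq:strict}, \eqref{eq:pressure} and Lemma \ref{lem:family}(c), the second is at least $r^{2s}(c-C\eps_0^{1/2})\,x_0^b\Lambda_0^s$. For $R$ large and $\eps_0$ small the sum is positive. This contradiction proves \eqref{eq:above}.

In particular $u\ge c$ on $F(\Delta_{\zeta_*})$. Since $F_0(\zeta_*)=0$, Lemma \ref{lem:family}(b) and (c) show that this set contains a fixed disc around the origin when $\eps_0$ is small. The lemma follows.
\end{proof}

\subsection{The compactness theorem}

\begin{theor}\label{th:compact}
Let $u_j$ be admissible functions, each with pressure $p_j$ bounded below (not necessarily uniformly in $j$). Assume that
\[
u_j\to u\ \hbox{ in }L^1_s,\qquad K(u_j,\cdot)\le K_c,\qquad\sup_j\Dis(u_j)<\infty .
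\]
\begin{enumerate}
\item[(a)] The limit $u$ is admissible. In $\Pos(u)$, $u_j\to u$ locally uniformly and $p_j\wto p$ in $H^1_{loc}$.
\item[(b)] There is a set $Z$, empty if $n<2$ and of Hausdorff dimension at most $s(n-2)$ if $n\ge2$, with the following property. If $z_0\notin Z\cup\Pos(u)$, and $K(u_j,\cdot)\le K_0$ in a fixed neighbourhood of $z_0$ for large $j$, where $K_0\ge0$, then $K(u,z_0)\le K_0$.
\end{enumerate}
\end{theor}

\begin{proof}
It suffices to argue along a subsequence of an arbitrary subsequence. So we may assume that $\mu_{u_j}$ converges weakly-$*$ to a finite measure $\mu$. Let $O$ be the open set of points having a neighbourhood on which $u_j\ge c>0$ for all large $j$. Clearly $O\subset\Pos(u)$.

On compact subsets of $O$ the gradients $\nabla p_j$ are bounded in $L^2$, and $p_j\to p=\Ls u$ as distributions. Hence $p_j\to p$ weakly in $H^1_{loc}(O)$ and strongly in $L^q_{loc}(O)$. By \eqref{eq:mean} and \eqref{eq:green}, $u_j\to u$ locally uniformly in $O$. By lower semicontinuity, $u^n|\nabla p|^2\dd z\le\mu$ on $O$. To prove (a) we must show that $O=\Pos(u)$ and that $u=0$ a.e. outside $O$.

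\smallskip
\noindent{\sc Step 1.} \emph{A criterion for belonging to $O$.}
Let $z_0\in\C$, $0<\beta\le s$ and $\kappa>K_0\ge0$. Assume that $K(u_j,\cdot)\le K_0$ near $z_0$ for large $j$, and that, after a rotation:
\begin{enumerate}
\item[(i)] for each compact $S\subset\HH$ and all small $r$, we have $z_0+rS\subset O$ and $u(z_0+rz)\ge\kappa r^\beta z_1^s$ for $z\in S$;
\item[(ii)] $\mu(B_r(z_0))=o(r^{\beta(n+2)-4s})$ as $r\to0$.
\end{enumerate}
We claim that $z_0\in O$.

Let $\bar p(r)$ be the mean of $p$ on $B_{r/4}(z_0+r)$. By (i) and (ii),
\[
\int_{B_{3r/4}(z_0+r)}|\nabla p|^2\le Cr^{-\beta n}\mu(B_{2r}(z_0))=o(r^{2\beta-4s}).
\]
The Poincar\'e inequality gives $\bar p(r)-\bar p(6r/5)=o(r^{\beta-2s})$. Since $\beta<2s$, summing over the scales yields $\bar p(r)=o(r^{\beta-2s})$.

Now consider $v_j=r^{-\beta}u_j(z_0+r\,\cdot)$. Fix $r$ small and then take $j$ large. By \eqref{eq:scaling}, $K(v_j,\cdot)\le K_0$ in $B_{20}$. The quantity $\mu_{v_j}(B_{20})$ is small by (ii). The mean pressure of $v_j$ on $B_{1/4}(1)$ is close to $r^{2s-\beta}\bar p(r)$, which is small. In view of (i), Lemma \ref{lem:slide} applies with $(\kappa+K_0)/2$ in place of $\kappa$. Thus $v_j\ge\eps_0$ in $B_{\eps_0}$ for all large $j$, which proves the claim.

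\smallskip
\noindent{\sc Step 2.} \emph{A component of $\Pos(u)$ that meets $O$ is contained in $O$.}
Otherwise there is a disc contained in $O$ whose boundary contains a point $z_0\in\Pos(u)\setminus O$. On this disc $u\ge c>0$ near $z_0$. So (i) holds with $\beta=s/2$ and any $\kappa>K_c$. Condition (ii) holds because its exponent is negative. Step 1 gives $z_0\in O$, a contradiction.

\smallskip
\noindent{\sc Step 3.} \emph{Every Lebesgue point $z_0$ of $u$ with value $h>0$ lies in $O$.}
Suppose not. Then there are $j_k\to\infty$ and $y_k\to z_0$ with $u_{j_k}(y_k)\to0$. We know that $u(z_0+\varrho\,\cdot)\to h$ in $L^1_s$ as $\varrho\to0$. So we can choose $\varrho_k\to0$ slowly enough that $\varrho_k\ge|y_k-z_0|$ and
\[
W_k:=u_{j_k}(z_0+\varrho_k\,\cdot)\to h\qquad\hbox{in }L^1_s .
\]
By the weak type maximal inequality, there are points $a_k\in B_1$ at which both $|W_k-h|$ and the maximal function of $|W_k-h|\chi_{B_4}$ tend to zero. Consequently,
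\[
\sup_{0<r\le2}\|W_k(a_k+r\,\cdot)-h\|_{L^1_s}\to0 .
\]
For large $k$, the closed set $\{W_k\le h/2\}$ meets $\overline B_1$ and does not contain $a_k$. Let $r_k\in(0,2]$ be its distance from $a_k$, and put $v_k=W_k(a_k+r_k\,\cdot)$.

By \eqref{eq:scaling}, the sequence $v_k$ satisfies the hypotheses of the theorem, with the constant limit $h$. Since $v_k>h/2$ in $B_1$, the set $O$ of this sequence is not empty. By Step 2 it is all of $\C$. Hence $v_k\to h$ locally uniformly. This is impossible, because $v_k\le h/2$ at some point of $\partial B_1$.

By Step 3, $u=0$ a.e. outside $O$, and $O$ meets every component of $\Pos(u)$. By Step 2, $O=\Pos(u)$. This proves (a).

\smallskip
\noindent{\sc Step 4.} \emph{Proof of {\rm(b)}.} Let
\[
Z=\Big\{z:\ \limsup_{r\to0}r^{-s(n-2)}\mu(B_r(z))>0\Big\}.
\]
This set is empty if $n<2$ and countable if $n=2$. If $n>2$, it has $\sigma$-finite $\mathcal H^{s(n-2)}$ measure \cite[Theorem 6.9]{Mat}. Let $z_0$ be as in (b), and suppose that $K(u,z_0)>\kappa>K_0$. Then (i) and (ii) hold with $\beta=s$. So $z_0\in O=\Pos(u)$, a contradiction.
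\end{proof}

\section{\bf Passage to the limit: Proof of Theorem \ref{th:main}}\label{sec:limit}

Let $(u_j,\rho_j,\Omega_j)$ be the solution given by Theorem \ref{th:lag} for $\sigma=j$. The right-hand side of its energy inequality does not contain $\sigma$. So Gronwall's lemma gives, for a.e. $t\le T$,
\begin{equation}\label{eq:uniform}
[u_j(t)]^2+|\Omega_j(t)|+j\int(u_j(t)-\rho_j(t))+\int_0^T\Dis(u_j)\le C(T).
\end{equation}
Hence $\rho_j$ is bounded in $L^\infty(0,T;L^2)$ and, by \eqref{eq:fluxbound}, $J(u_j)$ is bounded in $L^2(0,T;L^1)$. By the equation for $\rho_j$ and the Arzel\`a--Ascoli theorem, along a subsequence $\rho_j(t)\wto u(t)$ in $L^2$ for every $t$. The limit $u$ is weakly continuous in $L^2$, and $u(0)=u_0$. By \eqref{eq:uniform}, $u_j(t)\wto u(t)$ in $H^s$ for a.e. $t$. In particular $u$ is locally bounded in $H^s$, and so it is weakly continuous in $H^s$. Let $\Omega(t)$ be given by Lemma \ref{lem:helly} for $t>0$, and put $\Omega(0)=\Omega_0$.

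Fix $t$ outside a null set, and take any subsequence along which $\Dis(u_j(t))$ is bounded. Such subsequences exist by Fatou's lemma. We have $p_j\ge-j$ and, by Lemma \ref{lem:tip}, $K(u_j(t),\cdot)\le K_c$. So Theorem \ref{th:compact} applies.

By part (a), $u(t)$ is admissible. Moreover, each point of $\Pos(u(t))$ has a neighbourhood contained in $\Pos(u_j(t))\subset\Omega_j(t)$ for infinitely many $j$. Thus $\Pos(u(t))\subset\Omega(t)$, by Lemma \ref{lem:helly}(b).

By part (b), $K(u(t),\cdot)\le K_c$ outside a set $Z(t)$ of the size stated in Theorem \ref{th:main}. Each point of $\Omega(t)$ has a neighbourhood contained in $\Omega_j(t)$ for large $j$, and there $K(u_j(t),\cdot)=0$ by Lemma \ref{lem:tip}. So part (b) with $K_0=0$ gives $K(u(t),\cdot)=0$ in $\Omega(t)\setminus Z(t)$. This is the toughness condition.

Since $n<2/(1-s)$, we have $u_j^{n/2}\to u^{n/2}$ in $L^2_{loc}$ at time $t$. The fields $u_j^{n/2}\nabla p_j\,\chi_{\Pos(u_j)}$ are bounded in $L^2$. By part (a), each of their weak limits equals $u^{n/2}\nabla p$ on $\Pos(u(t))$. As $u(t)$ vanishes outside this set, we get along the subsequence
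\[
J(u_j(t))\to J(u(t))\ \hbox{ as distributions},\qquad\Dis(u(t))\le\liminf\Dis(u_j(t)).
\]

Lemma \ref{lem:select}, with $D_j=\Dis(u_j)$ and $a_j=\int J(u_j)\cdot\nabla\vf$, now gives \eqref{eq:weak}. Fatou's lemma, Lemma \ref{lem:helly}(a) and the weak convergence of $u_j(t)$ give \eqref{eq:energy} for a.e. $t$. Finally, any $t>0$ is the limit of an increasing sequence of times at which \eqref{eq:energy} holds and $u\in\X(\Omega)$. Both properties extend to $t$, because $u$ is weakly continuous and $\Omega(t)=\bigcup_{t'<t}\Omega(t')$. \qed

\section{\bf Open problems}\label{sec:open}

\noindent$\bullet$ {\sc Energy equality and uniqueness.}
We do not know whether \eqref{eq:energy} holds with equality, or whether a weak solution must coincide with a regular one as long as the latter exists. Proposition \ref{prop:penny} settles the second question only for a penny-shaped crack at rest.

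\medskip

\noindent$\bullet$ {\sc Regularity.}
The scaling \eqref{eq:scaling} suggests that, in the physical case, $u(t)$ is H\"older continuous across the front with exponent $2/5$ for a.e. $t$. It would be interesting to know whether the front has finite length, and whether the sets $Z(t)$ can be nonempty.

\medskip

\noindent$\bullet$ {\sc Point sources.}
Our source is distributed over part of the initial crack. Injection at a single point does infinite work, so it calls for a renormalized form of \eqref{eq:energy}.

\medskip

\noindent$\bullet$ {\sc Long time behaviour.}
For $s=1/2$, $n=3$ and a constant injection rate, the analysis of radial cracks in \cite{SD} predicts a radius of order $t^{2/5}$ for large times. We expect every weak solution to approach this penny-shaped regime.

\medskip

\noindent$\bullet$ {\sc Other exponents and dimensions.}
For $s<1/2$, the bound $n<2/(1-s)$ comes from the Sobolev inequality and is probably not optimal. An extension to $\R^d$, $d\ge3$, would need a substitute for Lemma \ref{lem:conformal}. Is $\Ls\phi^s\le0$ for every nonnegative subharmonic function $\phi$ on $\R^d$ of at most linear growth?

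\bigskip

\noindent 2020 \textit{Mathematics Subject Classification.} 35R11, 35R35, 35K65, 74R10, 76D08.

\smallskip

\noindent\textit{Keywords and phrases.} Fractional thin film equation, hydraulic fracture, Griffith's criterion, free boundary, conformal maps.

\begin{thebibliography}{99}

\bibitem{AL} {\sc F. J. Almgren, E. H. Lieb.} {\sl Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. {\bf 2} (1989), 683--773.

\bibitem{ADT} {\sc S. Almi, G. Dal Maso, R. Toader.} {\sl Quasi-static crack growth in hydraulic fracture}, Nonlinear Anal. {\bf 109} (2014), 301--318.

\bibitem{AC} {\sc H. W. Alt, L. A. Caffarelli.} {\sl Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. {\bf 325} (1981), 105--144.

\bibitem{BGK} {\sc M. Bertsch, L. Giacomelli, G. Karali.} {\sl Thin-film equations with ``partial wetting'' energy: existence of weak solutions}, Phys. D {\bf 209} (2005), 17--27.

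\bibitem{CRS} {\sc L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire.} {\sl Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. {\bf 12} (2010), 1151--1179.

\bibitem{DT} {\sc G. Dal Maso, R. Toader.} {\sl A model for the quasi-static growth of brittle fractures: existence and approximation results}, Arch. Ration. Mech. Anal. {\bf 162} (2002), 101--135.

\bibitem{DV} {\sc M. G. Delgadino, M. Vaughan.} {\sl Continuous symmetrizations and uniqueness of solutions to nonlocal equations}, arXiv:2310.13221.

\bibitem{DLST} {\sc N. De Nitti, S. Lisini, A. Segatti, R. Taranets.} {\sl Existence and finite speed of propagation of solutions for a multi-dimensional fractional thin-film equation}, arXiv:2404.03633.

\bibitem{Det} {\sc E. Detournay.} {\sl Mechanics of hydraulic fractures}, Annu. Rev. Fluid Mech. {\bf 48} (2016), 311--339.

\bibitem{FM} {\sc G. A. Francfort, J.-J. Marigo.} {\sl Revisiting brittle fracture as an energy minimization problem}, J. Mech. Phys. Solids {\bf 46} (1998), 1319--1342.

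\bibitem{GD} {\sc D. Garagash, E. Detournay.} {\sl The tip region of a fluid-driven fracture in an elastic medium}, J. Appl. Mech. {\bf 67} (2000), 183--192.

\bibitem{Get} {\sc R. K. Getoor.} {\sl First passage times for symmetric stable processes in space}, Trans. Amer. Math. Soc. {\bf 101} (1961), 75--90.

\bibitem{IM11} {\sc C. Imbert, A. Mellet.} {\sl Existence of solutions for a higher order non-local equation appearing in crack dynamics}, Nonlinearity {\bf 24} (2011), 3487--3514.

\bibitem{IM15} {\sc C. Imbert, A. Mellet.} {\sl Self-similar solutions for a fractional thin film equation governing hydraulic fractures}, Comm. Math. Phys. {\bf 340} (2015), 1187--1229.

\bibitem{Land} {\sc N. S. Landkof.} ``Foundations of Modern Potential Theory'', Springer, Berlin, 1972.

\bibitem{Lis} {\sc S. Lisini.} {\sl Fractional high order thin film equation: gradient flow approach}, arXiv:2007.00459.

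\bibitem{Mat} {\sc P. Mattila.} ``Geometry of Sets and Measures in Euclidean Spaces'', Cambridge University Press, Cambridge, 1995.

\bibitem{Mel} {\sc A. Mellet.} {\sl The thin film equation with non-zero contact angle: a singular perturbation approach}, Comm. Partial Differential Equations {\bf 40} (2015), 1--39.

\bibitem{MWW} {\sc A. Mikeli\'c, M. F. Wheeler, T. Wick.} {\sl A quasi-static phase-field approach to pressurized fractures}, Nonlinearity {\bf 28} (2015), 1371--1399.

\bibitem{MS} {\sc M. Mollaali, Y. Shen.} {\sl An Elrod--Adams-model-based method to account for the fluid lag in hydraulic fracturing in 2D and 3D}, Int. J. Fract. {\bf 211} (2018), 183--202.

\bibitem{Otto} {\sc F. Otto.} {\sl Lubrication approximation with prescribed nonzero contact angle}, Comm. Partial Differential Equations {\bf 23} (1998), 2077--2164.

\bibitem{PD} {\sc A. Peirce, E. Detournay.} {\sl An implicit level set method for modeling hydraulically driven fractures}, Comput. Methods Appl. Mech. Engrg. {\bf 197} (2008), 2858--2885.

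\bibitem{Pra} {\sc H. Prawitz.} {\sl \"Uber Mittelwerte analytischer Funktionen}, Ark. Mat. Astr. Fys. {\bf 20A} (1927), no. 6, 1--12.

\bibitem{RS} {\sc X. Ros-Oton, J. Serra.} {\sl The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. {\bf 213} (2014), 587--628.

\bibitem{SD} {\sc A. A. Savitski, E. Detournay.} {\sl Propagation of a penny-shaped fluid-driven fracture in an impermeable rock: asymptotic solutions}, Int. J. Solids Struct. {\bf 39} (2002), 6311--6337.

\bibitem{ST} {\sc A. Segatti, R. Taranets.} {\sl On $\alpha$-entropy solutions of a nonlocal thin film equation: existence and finite speed of propagation}, arXiv:2601.19808.

\bibitem{SV} {\sc A. Segatti, J. L. V\'azquez.} {\sl On a fractional thin film equation}, Adv. Nonlinear Anal. {\bf 9} (2020), 1516--1558; arXiv:1902.01264.

\bibitem{Tar} {\sc R. Tarhini.} {\sl Study of a family of higher order nonlocal degenerate parabolic equations: from the porous medium equation to the thin film equation}, J. Differential Equations {\bf 259} (2015), 5782--5812.

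\end{thebibliography}

\end{document}
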